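\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\theta}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Sum Rules and Scattering]{Sum Rules for Jacobi Matrices and
Scattering under a Local Szeg\H o Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be a Jacobi matrix whose spectral density $\mu'$ has a locally
integrable logarithm on an open set $S$. We show that if $a_n\to1$ and
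$b_n\to0$, however slowly, then wave operators modified by a position
dependent phase exist and are complete over $S$. The hypothesis on $\mu'$
cannot be weakened to integrability of $\Lambda(|\ln\mu'|)$ with
$\Lambda(s)=o(s)$. For coefficients that do not converge we obtain a
stationary phase formula for $e^{-itJ}$, valid in the $\ell^2$ norm. The
proofs use step-by-step sum rules weighted by harmonic measure. Their
unbounded term turns out to be the travel time of a wave packet.
\end{abstract}
\maketitle

\section{Introduction}

This paper describes the long time behavior of $e^{-itJ}$ for Jacobi matrices
\[
(J\psi)_n=a_{n-1}\psi_{n-1}+b_n\psi_n+a_n\psi_{n+1}\qquad(\psi_0=0)
\]
on $\ell^2=\ell^2(\{1,2,\dots\})$. Throughout, $a_n>0$, $b_n\in\bbR$, and
the sequences $a_n,a_n^{-1},b_n$ are bounded. We write $J_0$ for the matrix
with $a_n\equiv1$ and $b_n\equiv0$.

Let $\mu$ be the spectral measure of $\delta_1$, $\mu'$ its a.c.\ density,
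and $p_n$ its orthonormal polynomials. The transform
\[
(\F\psi)(E)\equiv\sqrt{\mu'(E)}\sum_n\psi_np_{n-1}(E)
\]
maps the a.c.\ subspace $\mathcal H_{\rm ac}$ unitarily onto
$L^2(\{\mu'>0\},dE)$, annihilates the singular subspace, and turns $J$ into
multiplication by $E$. Let $\F_0$ be this transform for $J_0$. The
\emph{Szeg\H o set} $S$ is the open set of points near which $\ln\mu'$ is
integrable. Sum rules show that $S$ is large for many classes of
coefficients. We ask whether the Szeg\H o condition by itself forces
scattering, and our first theorem says that it does.

\begin{theorem}\label{T1}
Assume $a_n\to1$ and $b_n\to0$. There are real numbers $\Xi_\pm(n,t)$ such
that, with
\[
U(t)\equiv e^{i\Xi_+(\cdot,t)}e^{-itJ_0}\chi_{(0,2)}(J_0)
+e^{i\Xi_-(\cdot,t)}e^{-itJ_0}\chi_{(-2,0)}(J_0),
\]
the limit $Wf\equiv\lim_{t\to\infty}e^{itJ}U(t)f$ exists for all
$f\in\Ran\chi_S(J_0)$ and equals $\F^*\F_0f$. In particular, $W$ is an
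isometry onto $\mathcal H_{\rm ac}\cap\Ran\chi_S(J)$, and $JW=WJ_0$.
\end{theorem}

{\it Remarks.} 1. Complex conjugation gives the case $t\to-\infty$. There
are two phases because the energies $E$ and $-E$ have the same speed.

2. The phases are read off from \eqref{Ueps} below. We make no claim that
unmodified or Dollard wave operators exist.

3. If $f\in\Ran\chi_{S\cap(0,2)}(J_0)$ and $\psi=Wf$, we get a statement
with no phases in it:
\begin{equation}\label{modulus}
\lim_{t\to\infty}\big\|\,|e^{-itJ}\psi|-|e^{-itJ_0}f|\,\big\|=0.
\end{equation}

Let $\partial b_n\equiv b_{n+1}-b_n$, and define $\partial a_n$ similarly.

\begin{corollary}\label{C2}
In each of the following cases $W$ is defined on all of $\ell^2$ and its
range is $\mathcal H_{\rm ac}$.
\begin{enumerate}
\item[(i)] $\sigma_{\rm ess}(J)=[-2,2]$ and $[-2,2]\setminus S$ is a null set.
\item[(ii)] $a_n\to1$, $b_n\to0$, and $a_{n+q}-a_n,\ b_{n+q}-b_n\in\ell^2$
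for some $q\ge1$.
\item[(iii)] $a_n-1,b_n\in\ell^4$ and $\partial^2a_n,\partial^2b_n\in\ell^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) we have $\mu'>0$ a.e.\ on $\sigma_{\rm ess}(J)=[-2,2]$, which implies
$a_n\to1$ and $b_n\to0$ \cite{D1}. Under the $\ell^2$ condition in (ii),
$\ln\mu'$ is integrable on each closed interval on which the discriminants
of all the ($q$-periodic) right limits of $J$ take values in $(-2,2)$
\cite{LL} (see also \cite{D2}). The only right limit here is the free one,
so $[-2,2]\setminus S$ is finite. In (iii),
$\int_{-2}^2\ln\mu'(x)\,(4-x^2)^{5/2}dx>-\infty$ by \cite{Ku}. Now apply
Theorem \ref{T1}.
\end{proof}

The Szeg\H o condition is sharp in the following sense.

\begin{theorem}\label{T3}
Let $\Lambda$ be continuous, increasing, and concave on $[0,\infty)$, with
$\Lambda(0)=0$ and $\Lambda(s)=o(s)$ as $s\to\infty$. There is a $J$ with
$a_n\to1$, $b_n\to0$, purely a.c.\ spectrum $[-2,2]$, $\mu'>0$ a.e.\ there,
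and
\[
\int_{-2}^2\Lambda(|\ln\mu'(x)|)\,dx<\infty,
\]
and there is a $\psi\in\Ran\chi_{(0,2)}(J)$, such that \eqref{modulus} fails
for every $f\in\Ran\chi_{(0,2)}(J_0)$.
\end{theorem}

Theorem \ref{T1} comes from a result that needs no convergence of the
coefficients. For $w\in\bbC_+$ put
\[
u_n(w)\equiv-\langle\delta_n,(J-w)^{-1}\delta_1\rangle,\qquad
q_n(w)\equiv\im w\sum_{j>n}|u_j(w)|^2,\qquad
v_n\equiv\frac{u_n}{\sqrt{q_n}}.
\]
Given a bounded open interval $I$, let $\Omega$ be the upper half-disc with
diameter $I$, and $\Gamma$ its arc. Let $\gamma_n$ be the bounded harmonic
function on $\Omega$ equal to $0$ on $I$ and to $\frac12\ln(q_0/q_n)$ on
$\Gamma$. We call
\[
\tau_n(E)\equiv\partial_y\gamma_n(E+iy)|_{y=0}\qquad(E\in I)
\]
the \emph{travel time} to the site $n$. It is real analytic in $E$ and
increasing in $n$. For $J_0$ it equals $n(4-E^2)^{-1/2}$. With the principal
square root, let
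\[
\alpha(\beta)\equiv\frac{ie^{i\beta/2}}{\sqrt{-2i\beta}},\qquad
\vartheta(x)\equiv\min\{1,(|x|-1)_+\}.
\]
For $g\in C_c(I)$ and $\eps>0$ define
\begin{equation}\label{Ueps}
(U_\eps(t)g)_n\equiv t^{-1/2}\!\!\sum_{E:\ \tau_n(E)=t}\!\!
\vartheta(\beta/\eps)\,\alpha(\beta)\,e^{-itE}\,v_n(E+it^{-1/2})\,g(E),
\end{equation}
where $\beta=\tau_n'(E)/t$ and terms with $|\beta|\le\eps$ are omitted.

\begin{theorem}\label{T4}
If $\ln\mu'\in L^1(I)$ and $g\in C_c(I)$, then
\[
\lim_{\eps\downarrow0}\ \limsup_{t\to\infty}\
\|e^{-itJ}\F^*g-U_\eps(t)g\|=0.
\]
\end{theorem}

{\it Remark.} Thus the wave at site $n$ and time $t$ is made up of the
finitely many energies whose travel time is $t$. The cutoff only removes
caustics. By \cite{LL}, the theorem applies, for example, when
$\partial a_n,\partial b_n\in\ell^2$ and
$\bar I\subset(\limsup(b_n-2a_n),\liminf(b_n+2a_n))$. Such coefficients may
oscillate forever.

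Let us compare this with earlier work. Christ and Kiselev \cite{CK}
constructed modified wave operators for $-d^2/dx^2+V$ with $V\in L^p$,
$p<2$, and Denisov \cite{D3} did so for $V\ln(2+x)\in L^2$ (see also
\cite{DM}). The survey \cite{DK} lists the case $V\in L^2$ as open. The
closest result for Jacobi matrices is that of Denisov and Young \cite{DY},
who prove existence and completeness under the Szeg\H o condition on all of
$[-2,2]$ together with an extra hypothesis on the associated Verblunsky
coefficients. All these perturbations are square summable. For slower
decay, long range scattering theory requires regularity or a special
structure of the potential. Position dependent modifiers come from that
theory \cite{Y,DG}. Theorems \ref{T1} and \ref{T4} assume no rate of decay
and no regularity, and their hypothesis is local in energy.

For Dirac operators and strings, Bessonov \cite{B} and Bessonov and Denisov
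\cite{BD2} proved that the Szeg\H o condition implies scattering. There all
energies travel together, so mean square asymptotics of eigenfunctions at a
single position suffice. For $e^{-itJ}$ the position depends on the energy.
Pointwise asymptotics would be the natural substitute, but they can fail
even in the Szeg\H o class \cite{D4}.

Our starting point is the idea of Zlato\v s \cite{Z}, which builds on
\cite{KS,SZ}. One writes a step-by-step sum rule with a nonnegative weight
and keeps the contribution of the outside spectrum as a separate term of
known sign, which is allowed to diverge. We take harmonic measure as the
weight. The divergent term is then $\gamma_n$, and it determines the
dynamics. Local sum rules appear in \cite{Ki,D2}. Our $Z_n$ below is a local
version of the entropy function of \cite{BD1}, where its monotonicity along
the Schur algorithm is a basic tool. Our substitute for that monotonicity
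uses the shift invariance of reflection probabilities, as in \cite{BP,R}.

Section \ref{s2} derives the sum rules (Theorem \ref{T5}) and their
consequences for eigenfunctions. Section \ref{s3} builds wave packets from
these and proves Theorems \ref{T4}, \ref{T1}, and \ref{T3}, in this order.

\section{Local Sum Rules for Jacobi Matrices}\label{s2}

Fix $I$ with $\ln\mu'\in L^1(I)$ and a compact interval $K\subset I$.
Positive constants $c,C$ depend only on $J,I,K$. The letter $z$ always
denotes a point $E+i\eta$ with $E\in K$ and $\eta>0$ small.

With $a_0=u_0=1$ we have
\begin{equation}\label{eq}
a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}=wu_n\qquad(n\ge1).
\end{equation}
The function $M_n\equiv-a_nu_{n+1}/u_n$ is $a_n^2$ times the Borel transform
of the spectral measure of $J$ with its first $n$ rows and columns deleted.
Hence
\begin{equation}\label{Mbd}
|M_n(w)|\le\frac C{\im w},\qquad \im M_n(w)\ge\frac{c\,\im w}{1+|w|^2}.
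\end{equation}
From \eqref{eq} we get
\begin{equation}\label{ric}
M_n=b_n-w-\frac{a_{n-1}^2}{M_{n-1}},\quad q_n=|u_n|^2\im M_n,\quad
\frac{q_{n-1}}{q_n}=1+\frac{\im w}{\im M_n}.
\end{equation}
In particular, $|v_n|^2=1/\im M_n$. All these functions have boundary values
at a.e.\ $x\in I$, and $q_n(x)=q_0(x)=\pi\mu'(x)$ there.

By reflection, $\gamma_n=\im\Theta_n$, where $\Theta_n$ is analytic in the
disc $B$ with diameter $I$ and real on $I$. Then $\tau_n=\Theta_n'$ and
$\tau_0=0$. By \eqref{Mbd} and \eqref{ric}, the values of
$\gamma_n-\gamma_{n-1}$ on $\Gamma$ lie between $c(\im w)^2$ and $C$. So
\begin{equation}\label{tau}
c\le\tau_n-\tau_{n-1}\le C\quad\text{on }K,
\end{equation}
and $\tau_n-\tau_{n-1}$ is bounded on compact subsets of $B$, uniformly in
$n$. The same then holds for each of its derivatives.

Let $\omega_z$ be the harmonic measure of $\Omega$ and $P_z$ the Poisson
kernel of $\bbC_+$. The density of $\omega_z$ is at most $C\eta$ on $\Gamma$
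and at most $P_z$ on $I$. It is $P_z+O(\eta)$ on compact subsets of $I$.

Let $F:\bbC_+\to\bbC_+$ be analytic. Since $\ln F$ has bounded imaginary
part and $\im F$ is positive,
\begin{equation}\label{outer}
\ln|F(z)|=\int\ln|F|\,d\omega_z,\qquad\int\im F\,d\omega_z\le\im F(z).
\end{equation}
So Jensen's inequality shows that the Szeg\H o-type integral
\[
Z(F,z)\equiv\ln\im F(z)-\int\ln\im F\,d\omega_z
\]
is nonnegative. For $w,w'\in\bbC_+$ let
\[
\rho(w,w')\equiv\ln\frac{|w+w'|^2}{4\im w\,\im w'}\ge0.
\]
Applying \eqref{outer} to $F-\overline{F(z)}$ gives
\begin{equation}\label{Zrho}
Z(F,z)=\int\rho\big(F,-\overline{F(z)}\big)d\omega_z
=-\int\ln\Big(1-\Big|\frac{F-F(z)}{F-\overline{F(z)}}\Big|^2\Big)d\omega_z.
\end{equation}
We write $Z_n(z)\equiv Z(M_n,z)$. Our hypothesis and \eqref{Mbd} show that
$Z_0(z)<\infty$.

\begin{theorem}\label{T5}
There is a $C_0\ge1$ such that the following hold with
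$\kappa(z)\equiv Z_0(z)+C_0\eta$.
\begin{enumerate}
\item[(i)] For $n\ge1$,
\[
Z_0(z)+2\gamma_n(z)=\sum_{j=1}^n\ln\Big(1+\frac{\eta}{\im M_j(z)}\Big)+Z_n(z).
\]
\item[(ii)] For $n\ge2$, $\ 0\le Z_n(z)\le\kappa(z)$.
\item[(iii)] $\int_K\kappa(E+i\eta)\,dE\to0$ as $\eta\downarrow0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) We have $\ln|u_n|=\sum_{j<n}\ln|M_j/a_j|$, so \eqref{outer} gives
$\ln q_n(z)-Z_n(z)=\int\ln q_n\,d\omega_z$. Subtract the same identity for
$n=0$, and use $q_n=q_0$ on $I$ and \eqref{ric}.

(ii) Define $L_0\equiv-\overline{M_0(z)}$ and
$L_n(w)\equiv w-b_n-a_{n-1}^2/L_{n-1}(w)$. These are rational functions with
positive imaginary part on $\overline{\bbC_+}$. By \eqref{ric},
\[
M_n+L_n=-a_{n-1}^2\frac{M_{n-1}+L_{n-1}}{M_{n-1}L_{n-1}}.
\]
On $I$ we also have $\im M_n=a_{n-1}^2\im M_{n-1}/|M_{n-1}|^2$, and likewise
for $L_n$. Therefore $\rho(M_n,L_n)=\rho(M_0,L_0)$ a.e.\ on $I$. Applying
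\eqref{outer} to $M_n+L_n$ now gives a second sum rule,
\begin{multline*}
Z_n(z)+Z(L_n,z)+\rho(M_n(z),L_n(z))\\
=\int_I\rho(M_0,L_0)\,d\omega_z+\int_\Gamma\rho(M_n,L_n)\,d\omega_z.
\end{multline*}
The three terms on the left are nonnegative. The first integral is at most
$Z_0(z)$ by \eqref{Zrho}. For $n\ge2$ and $w\in\Gamma$ we have
$\im L_n\ge\im w$ and $|L_n|\le C/\im w$, whatever $L_0$ is. With
\eqref{Mbd} this gives $\rho(M_n,L_n)\le C+4|\ln\im w|$ on $\Gamma$. So the
second integral is at most $C\eta$.

(iii) For a.e.\ $E$, both terms in the definition of $Z_0(E+i\eta)$ tend to
$\ln\pi\mu'(E)$. Moreover,
\[
0\le Z_0(z)\le\ln^+\im M_0(z)+\int_IP_z\,|\ln\pi\mu'|\,dx+C.
\]
As functions of $E$, the first term on the right is bounded in $L^2(K)$,
because $\int\im M_0(E+i\eta)\,dE=\pi$, and the second converges in $L^1$.
So the family is uniformly integrable.
\end{proof}

We record two consequences. For $n\ge2$,
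\begin{equation}\label{q}
q_n(z)=q_0(z)\exp\big(-2\gamma_n(z)+O(\kappa(z))\big).
\end{equation}
Next, $\eta|v_n(z)|^2\le C$ by \eqref{Mbd}, so
$\eta|v_n|^2\le C\ln(1+\eta|v_n|^2)$. Since
$\gamma_n(z)-\gamma_{n-1}(z)\le C\eta$, we get for $2\le k<l$
\begin{equation}\label{win}
\eta\sum_{n=k+1}^l|v_n(z)|^2\le C\big(\eta(l-k)+\kappa(z)\big).
\end{equation}

In the next three lemmas, $o(1)$ refers to the limit $\kappa(z)\to0$, which
forces $\eta\to0$. It is uniform in $E\in K$ and $n\ge2$.

\begin{lemma}\label{L6}
With $w=E+\eta\zeta$,
\begin{align*}
M_n(w)&=M_n(z)+o(1)\im M_n(z),\\
v_n(w)&=v_n(z)\,e^{i\re(\Theta_n(w)-\Theta_n(z))}(1+o(1)).
\end{align*}
The errors tend to zero uniformly for $\zeta$ in compact subsets of
$\bbC_+$, and in measure for $\zeta$ in bounded subsets of $\bbR$.
\end{lemma}

\begin{proof}
Let $D_n$ be an outer function on $\Omega$ with $|D_n|^2=\im M_n$ on
$\partial\Omega$. The functions $\ln|u_n|$ and $\ln|D_0/D_n|-\gamma_n$ are
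Poisson integrals of the same boundary function. So, after adjusting a
unimodular constant, $u_n=e^{i\Theta_n}D_0/D_n$.

For $n=0$ and for $n\ge2$ consider the $H^2(\Omega)$ functions
\[
h=\frac{D_n}{D_n(z)}-1,\qquad k=\frac{M_n-M_n(z)}{M_n-\overline{M_n(z)}}.
\]
Since $|D_n(z)|^2=e^{-Z_n(z)}\im M_n(z)$, \eqref{outer} and \eqref{Zrho} give
\[
\int|h|^2d\omega_z\le e^{Z_n(z)}-1,\qquad\int|k|^2d\omega_z\le Z_n(z).
\]
Both bounds are $o(1)$ by Theorem \ref{T5}(ii). For $\zeta$ in a compact
subset of $\bbC_+$, Harnack's inequality bounds $\omega_w$ by a constant
multiple of $\omega_z$. On bounded sets of real $\zeta$, the measure
$\omega_z$ dominates a constant multiple of $d\zeta$. Hence $h(w)$ and
$k(w)$ are $o(1)$ in both senses. It remains to note that
$|v_n|=(\im M_n)^{-1/2}$ and $\arg v_n=\re\Theta_n+\arg D_0-\arg D_n$.
\end{proof}

This allows us to find the spectral representation of the tails of $u(z)$.
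Let $\xi_n\equiv\chi_{(n,\infty)}u(z)/\sqrt{q_n(z)}$, so that
$\|\xi_n\|^2=1/\eta$, and let
\[
\xi_n^0(\lambda)\equiv-\chi_I(\lambda)\,
\frac{e^{i\re\Theta_n(z)-i\Theta_n(\lambda)}}{\sqrt\pi\,(\lambda-z)}.
\]

\begin{lemma}\label{L7}
We have $\|\xi_n-\F^*\xi_n^0\|=o(\eta^{-1/2})$.
\end{lemma}

\begin{proof}
For a.e.\ $\lambda\in I$ we have
$\im u_n(\lambda)=-\pi\mu'(\lambda)p_{n-1}(\lambda)$. Hence
\[
\F\delta_n=\frac i{2\sqrt\pi}(v_n-\overline{v_n}),\qquad
a_nv_{n+1}=-M_nv_n\qquad\text{on }I.
\]
Also $(J-z)\xi_n=-v_n(z)(M_n(z)\delta_n+a_n\delta_{n+1})$. It follows that
$(\lambda-z)(\F\xi_n)(\lambda)$ equals
\[
\frac{iv_n(z)}{2\sqrt\pi}\Big[\big(M_n(\lambda)-M_n(z)\big)v_n(\lambda)
+\big(M_n(z)-\overline{M_n(\lambda)}\big)\overline{v_n(\lambda)}\Big].
\]
Put $\lambda=E+\eta s$. By Lemma \ref{L6}, $\eta(\F\xi_n-\xi_n^0)\to0$
locally in measure in $s$. This difference is bounded in $L^2(ds)$, and
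$\eta|\xi_n^0|\le(\pi(1+s^2))^{-1/2}$. Therefore
$\eta\langle\F\xi_n-\xi_n^0,\xi_n^0\rangle\to0$. Since
$\eta\|\xi_n^0\|^2\to1=\eta\|\xi_n\|^2$, expanding the square of the norm
finishes the proof.
\end{proof}

\section{Dynamical Consequences}\label{s3}

From now on $\eta\equiv t^{-1/2}$. For $E\in K$ let
\[
y_n=y_n(E)\equiv\eta(\tau_n(E)-t).
\]
By \eqref{tau}, $c\eta\le y_{n+1}-y_n\le C\eta$. Let $N(E)$ be the first $n$
with $y_n\ge0$, so that $ct\le N(E)\le Ct$. Put
$\beta=\beta_t(E)\equiv\tau'_{N(E)}(E)/t$, and note that $|\beta|\le C$.

If $y_n$ stays bounded, then $n=N(E)+O(1/\eta)$. Taylor's formula and the
bounds following \eqref{tau} then give, for bounded complex $\zeta$,
\begin{equation}\label{taylor}
\Theta_n(E+\eta\zeta)=\Theta_n(E)+(y_n+\eta t)\zeta+\tfrac12\beta\zeta^2+O(\eta).
\end{equation}
By Cauchy's estimates this may be differentiated in $\zeta$.

Let $Y\ge1$, and let $f\in C^1(\bbR)$ be supported in $[-Y,Y]$. We write
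$\hat f(s)=\int f(y)e^{-iys}dy$ and define the wave packet
\[
(\Phi_f)_n\equiv\eta\,e^{-itE}f(y_n)\,e^{y_n+\eta t}\,u_n(z)/\sqrt{q_0(z)}.
\]

\begin{lemma}\label{L8}
For fixed $Y$, uniformly for $f$ in bounded subsets of $C^1$, the following
hold.
\begin{enumerate}
\item[(i)] $(\Phi_f)_n=\eta\,e^{-itE}f(y_n)v_n(z)(1+o(1))$.
\item[(ii)] $\|\Phi_f-e^{-itJ}\F^*(\chi_IG)\|=o(\eta^{1/2})$, where
\[
G(E+\eta s)\equiv-i\pi^{-1/2}e^{-i\beta(1+s^2)/2}\hat f(s).
\]
\item[(iii)] $\|(J-E)\Phi_f\|\le C\eta^{3/2}Y^{1/2}\|f\|_{C^1}$ once
$\kappa(z)$ is small enough.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{q} and \eqref{taylor} with $\zeta=i$,
\begin{equation}\label{qwin}
e^{\eta t}\sqrt{q_n(z)/q_0(z)}=e^{-y_n}(1+o(1))\qquad(|y_n|\le Y+1).
\end{equation}
This proves (i).

(ii) Let $h(y)=e^yf(y)$ and $\Delta_k=h(y_{k+1})-h(y_k)$. Then
$h(y_n)=\sum_{k<n}\Delta_k$, and $\sum_k|\Delta_k|$ is bounded. By
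\eqref{qwin} and Lemma \ref{L7},
\[
\Phi_f=\eta\,e^{-itE}\sum_k\Delta_ke^{-y_k}\F^*\xi_k^0+o(\eta^{1/2}).
\]
With $\lambda=E+\eta s$, \eqref{taylor} shows that locally uniformly in $s$,
\[
\eta\,e^{-itE}\xi_k^0(\lambda)=
-\frac{e^{-it\lambda-i\beta(1+s^2)/2}\,e^{-iy_ks}}{\sqrt\pi\,(s-i)}+o(1).
\]
Also, locally uniformly in $s$,
\[
\sum_k\Delta_ke^{-(1+is)y_k}=\int h'(y)e^{-(1+is)y}dy+o(1)
=i(s-i)\hat f(s)+o(1).
\]
So $\eta e^{-itE}\sum_k\Delta_ke^{-y_k}\xi_k^0-e^{-it\lambda}\chi_IG\to0$
locally uniformly in $s$. Both terms are $O((1+|s|)^{-1})$, so the
difference tends to zero in $L^2(ds)$. This is (ii).

(iii) By \eqref{eq}, the operator $J-z$ maps the sequence $h(y_n)u_n$ to
$a_n\Delta_nu_{n+1}-a_{n-1}\Delta_{n-1}u_{n-1}$. We have
$|\Delta_n|\le C\eta e^{y_n}\|f\|_{C^1}$. So \eqref{qwin} and \eqref{win}
yield
\[
\big(\|(J-z)\Phi_f\|+\eta\|\Phi_f\|\big)^2\le
C\eta^4\|f\|_{C^1}^2\sum_{|y_n|\le Y+1}|v_n(z)|^2
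\le C\eta^3Y\|f\|_{C^1}^2.\qedhere
\]
\end{proof}

We also need to know that caustics occupy few energies.

\begin{lemma}\label{L9}
We have $\lim_{\eps\downarrow0}\limsup_{t\to\infty}
|\{E\in K:|\beta_t(E)|\le\eps\}|=0$.
\end{lemma}

\begin{proof}
Suppose these sets have measure at least $c_0>0$ along some $\eps_\nu\to0$
and $t_\nu\to\infty$. Extend $\tau_n$ to real $n\ge0$ by linear
interpolation. Along a subsequence, $\tau_{xt_\nu}(\lambda)/t_\nu$ converges
locally uniformly to a function $T(x,\lambda)$ that is analytic in
$\lambda\in B$. For $\lambda\in K$, each $\partial_\lambda^kT$ is Lipschitz
in $x$, and $T$ increases in $x$ with slope at least $c$.

Define $x(E)$ by $T(x(E),E)=1$, and let
$B_k(E)\equiv(\partial_\lambda^kT)(x(E),E)$. Then $\beta_{t_\nu}\to B_1$
uniformly on $K$, so the zero set of $B_1$ has measure at least $c_0$. If
$B_1(E)=0$, then
\[
|x(E')-x(E)|\le C|T(x(E),E')-1|=O(|E'-E|^2),
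\]
and therefore $B_k'(E)=B_{k+1}(E)$ for all $k$. So $B_{k+1}$ vanishes at
each non-isolated point of $\{B_1=\dots=B_k=0\}$. There are only countably
many isolated points, so all $B_k$, $k\ge1$, vanish at some $E$. This means
that $T(x(E),\cdot)\equiv1$.

With $n_\nu=\lfloor x(E)t_\nu\rfloor$ we get
$\gamma_{n_\nu}(w)/t_\nu\to\im w$ on $\Omega$. By \eqref{q} and \eqref{Mbd},
also $-t_\nu^{-1}\ln|u_{n_\nu}(w)|\to\im w$ on an open set. These harmonic
functions are locally uniformly bounded on $\bbC_+$, so the convergence
holds on all of $\bbC_+$. But \eqref{Mbd} gives
$|\ln|u_n(iy)||\le Cn\ln y$ for $y\ge2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $K$ contain $\supp g$ in its interior, and fix $\eps>0$ and $R\ge1$.
Now $o(1)$ refers to $t\to\infty$ with $\eps,R$ fixed. Constants $C_\eps$ do
not depend on $R$.

\emph{Step 1: a partition in energy.} Take $0\le\varphi\in C_c^\infty(-1,1)$
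with $\sum_j\varphi(\cdot-j)=1$. Let
\[
E_j=\sigma+jR\eta,\qquad z_j=E_j+i\eta,\qquad
X_j(\lambda)=\varphi\Big(\frac{\lambda-E_j}{R\eta}\Big),\qquad
\beta_j=\beta_t(E_j).
\]
We only consider those $j$ with $|E_j-\lambda|\le R\eta$ for some
$\lambda\in\supp g$. There are at most $C/(R\eta)$ of them. By averaging
over $\sigma$, we can choose it so that
\[
R\eta\sum_j\kappa(z_j)\le\kappa_t^2\equiv\int_K\kappa(E+i\eta)\,dE.
\]
Call $j$ \emph{good} if $\kappa(z_j)\le\kappa_t$, and \emph{bad} otherwise.
Theorem \ref{T5}(iii) gives $\kappa_t\to0$. So Lemmas \ref{L6} and \ref{L8}
apply uniformly at the good $z_j$, and
\begin{equation}\label{bad}
R\eta\sum_{j\text{ bad}}(1+\kappa(z_j))\le\kappa_t+\kappa_t^2=o(1).
\end{equation}

\emph{Step 2: windows in space.} Let $E_*=E_j+\eta s$ with $|s|\le R$. If
$\tau_n(E_*)=t$ or $n=N(E_*)$, then $n\le Ct$ and $|y_n(E_j)|\le CR$. So $n$
lies in the window
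\[
\N_j\equiv\{n:|y_n(E_j)|\le Y\},\qquad Y=C_1R,
\]
if $C_1$ is large. We also take $C_1\ge1+\sup|\beta_t|$. For $n\in\N_j$,
\eqref{taylor} gives
\begin{equation}\label{root}
\eta(\tau_n(E_*)-t)=y_n(E_j)+\beta_js+o(1),\qquad
\tau_n'(E_*)/t=\beta_j+o(1).
\end{equation}
Hence $U_\eps(t)(gX_j)=0$ for large $t$ unless $|\beta_j|\ge\eps/2$. We call
such $j$ \emph{active}. For them $U_\eps(t)(gX_j)$ is supported in $\N_j$,
and each $n$ has at most one root $E_*$ in $\supp X_j$.

Each $n$ lies in at most $C_\eps$ active windows. To see this, cut $K$ into
intervals of length at most $c\eps$. If one of them contains an active $E_j$
with $n\in\N_j$, then $|\tau_n'|\ge\eps t/4$ on all of it, because
$|\tau_n''|\le Ct$. The condition $|\tau_n(E_j)-t|\le Y/\eta$ then leaves
room for at most $C_\eps$ points $E_j$ in that interval. Thus
\begin{equation}\label{overlap}
\Big\|\sum_{j\text{ active}}x_j\Big\|^2\le C_\eps\sum_j\|x_j\|^2
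\qquad\text{if }\supp x_j\subset\N_j.
\end{equation}

\emph{Step 3: $U_\eps(t)g$ as a sum of packets.} Harnack's inequality for
$\im M_n$ gives $|v_n(E_*+i\eta)|\le C_R|v_n(z_j)|$. So \eqref{win} shows
that $\|U_\eps(t)(gX_j)\|^2=O(\eta(1+\kappa(z_j)))$. By \eqref{bad} and
\eqref{overlap}, the bad $j$ contribute $o(1)$ in total.

Let $\mathcal G$ be the set of good active $j$. For $j\in\mathcal G$ put
\[
g_j=g(E_j)\vartheta(\beta_j/\eps),\qquad
f_j(y)=\alpha(\beta_j)\,e^{-iy^2/(2\beta_j)}\,
\varphi\Big(\frac{-y}{R\beta_j}\Big),
\]
and let $\Phi_j$ be the packet $\Phi_{f_j}$ at the energy $E_j$. Note that
$\|f_j\|_{C^1}\le C_\eps R$.

Let $n\in\N_j$ and $y_n=y_n(E_j)$. If $\tau_n(E_*)=t$ for some
$E_*=E_j+\eta s$ with $|s|\le R$, then $s=-y_n/\beta_j+o(1)$ by
\eqref{root}. Lemma \ref{L6} and \eqref{taylor} then give
\begin{align*}
e^{-itE_*}v_n(E_*+i\eta)
&=e^{-itE_j}v_n(z_j)\,e^{i(y_ns+\beta_js^2/2)}(1+o(1))\\
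&=e^{-itE_j}v_n(z_j)\,e^{-iy_n^2/(2\beta_j)}(1+o(1)).
\end{align*}
If there is no such root, then $|y_n/\beta_j|\ge R-o(1)$ by \eqref{root}, so
$f_j(y_n)=o(1)$. In both cases Lemma \ref{L8}(i) yields
\[
\big|\big(U_\eps(t)(gX_j)-g_j\Phi_j\big)_n\big|\le o(1)\,\eta\,|v_n(z_j)|.
\]
Summing with the help of \eqref{win} and \eqref{overlap}, we obtain
\begin{equation}\label{A}
\Big\|U_\eps(t)g-\sum_{j\in\mathcal G}g_j\Phi_j\Big\|=o(1).
\end{equation}

\emph{Step 4: comparison with the true evolution.} The substitution
$y=-\beta_jr$ shows that for $f=f_j$, the function $G$ in Lemma \ref{L8} is
\[
G(E_j+\eta s)=\sqrt{\frac{i\beta_j}{2\pi}}
\int e^{-i\beta_j(s-r)^2/2}\varphi(r/R)\,dr.
\]
This is the Fourier multiplier $e^{i\xi^2/(2\beta_j)}$ applied to
$\varphi(\cdot/R)$. It therefore differs from $\varphi(s/R)$ by at most
$C_\eps R^{-3/2}$ in $L^2(ds)$. So by Lemma \ref{L8}, the vectors
$r_j\equiv\Phi_j-e^{-itJ}\F^*X_j$ satisfy
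\[
\|r_j\|^2\le\eta\,(C_\eps R^{-3}+o(1)),\qquad
\|(J-E_j)r_j\|^2\le C_\eps R^3\eta^3.
\]
The weights $m_j(x)=R^2+R^{-4}\eta^{-2}(x-E_j)^2$ satisfy
$\sum_jm_j(x)^{-1}\le C$ for all real $x$. The Cauchy--Schwarz inequality in
the spectral representation of $J$ now gives
\begin{equation}\label{B}
\Big\|\sum_{j\in\mathcal G}g_jr_j\Big\|^2
\le C\|g\|_\infty^2\sum_{j\in\mathcal G}\langle r_j,m_j(J)r_j\rangle
\le C_\eps\|g\|_\infty^2R^{-2}+o(1).
\end{equation}

Finally, $\sum_jg(E_j)X_j\to g$ uniformly. This sum differs from
$\sum_{\mathcal G}g_jX_j$ by at most $\|g\|_\infty$, and only on the sets
$\supp X_j$ with $j$ bad or $|\beta_j|<2\eps$. The former have total measure
$o(1)$ by \eqref{bad}. The latter lie in $\{|\beta_t|\le3\eps\}$ by
\eqref{root} with $n=N(E_*)$. We combine this with \eqref{A} and \eqref{B}
and let $R\to\infty$ to get
\begin{multline*}
\limsup_{t\to\infty}\|U_\eps(t)g-e^{-itJ}\F^*g\|\\
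\le\|g\|_\infty\limsup_{t\to\infty}|\{E\in K:|\beta_t(E)|\le3\eps\}|^{1/2}.
\end{multline*}
Lemma \ref{L9} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Up to a countable set, $S$ is a disjoint union of open intervals $I$, each
contained in $(0,2)$ or in $(-2,0)$, with $\ln\mu'\in L^1(I)$. Fix one of
them, let $g\in C_c(I)$, and take $K$ as in the previous proof.

The functions $M_n$ converge on $\bbC_+$ to the free Borel transform $m$,
which satisfies $1+\im w/\im m=|m|^{-2}$. By dominated convergence,
$\gamma_n-\gamma_{n-1}\to-\ln|m|$ on $\Omega$, and
\begin{equation}\label{free}
\tau_n-\tau_{n-1}\to\tau_*,\qquad\tau_*(E)\equiv(4-E^2)^{-1/2},
\end{equation}
locally uniformly in $B$. As $\tau_*'\ne0$ on $I$, for large $t$ the equation
$\tau_n(E)=t$ has at most one root $E^n$ in $K$. It satisfies
\[
E^n=E^n_0+o(1),\qquad \frac{\tau_n'(E^n)}t=\frac{E^n}{4-(E^n)^2}+o(1),
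\]
where $E^n_0\equiv\pm\sqrt{4-n^2/t^2}$ has the sign of $I$. Conversely, such
a root exists whenever $E_0^n$ is close to $\supp g$. For small $\eps$ and
large $t$ the cutoff in \eqref{Ueps} therefore equals $1$, and
$e^{-itJ}\F^*g-U_\eps(t)g\to0$.

We claim that
\begin{equation}\label{amp}
\frac1t\sum_{n:\,E^n\in\supp g}
\Big|\,|v_n(E^n+i\eta)|-\sqrt{2\tau_*(E^n)}\,\Big|^2\to0.
\end{equation}
Use the windows of the previous proof with $R=1$. The bad $j$ contribute
$o(1)$ by Harnack's inequality, \eqref{win}, and \eqref{bad}. For good $j$,
Lemma \ref{L6} and \eqref{win} allow us to replace $E^n$ by
$E\equiv E_j=2\cos\tht$, where $\tht\in(0,\pi)$. Since
$2\tau_*(E)=1/\sin\tht$, it is enough to prove that, uniformly in good $j$,
\begin{equation}\label{amp2}
\eta\sum_{n\in\N_j}\big|\,|v_n(z_j)|-(\sin\tht)^{-1/2}\big|^2=o(1).
\end{equation}

All functions below are evaluated at $z_j$. Let $k=\min\N_j-1$ and
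$Q=\sum_{n>k}|u_n|^2=q_k/\eta$. By \eqref{q} and \eqref{free},
\[
q_n=(1+o(1))\,q_k\,e^{-2\eta(n-k)(\tau_*(E)+o(1))}
\]
uniformly in $n\ge k-1$. Hence $\sum_{n>k}q_n=(\sin\tht+o(1))Q$. Also
$|u_k|^2+|u_{k+1}|^2=(q_{k-1}-q_{k+1})/\eta=o(Q)$.

Multiplying \eqref{eq} by $\overline{u_n}$ and summing over $n>k$ gives
$2\re\sum_{n>k}u_{n+1}\overline{u_n}=(E+o(1))Q$. Since also
$\im(u_{n+1}\overline{u_n})=-q_n/a_n$, we find that
$\sum_{n>k}u_{n+1}\overline{u_n}=(e^{-i\tht}+o(1))Q$. Therefore
\[
\sum_{n>k}|u_{n+1}-e^{-i\tht}u_n|^2=o(Q).
\]
For $n\in\N_j$ we have $q_n\ge c\eta Q$, and
\[
\frac{|u_{n+1}-e^{-i\tht}u_n|^2}{q_n}
\ge\frac{(\im M_n-a_n\sin\tht)^2}{a_n^2\im M_n}
\ge c\,\big|\,|v_n|-(a_n\sin\tht)^{-1/2}\big|^2.
\]
This proves \eqref{amp2}, and hence \eqref{amp}.

Inserting \eqref{amp} into \eqref{Ueps} shows that, up to an error which
tends to zero in $\ell^2$,
\begin{equation}\label{asym}
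(e^{-itJ}\F^*g)_n=t^{-1/2}\,e^{i\phi(n,t)}\,
\frac{(4-(E_0^n)^2)^{1/4}}{|E_0^n|^{1/2}}\,g(E_0^n).
\end{equation}
The right side is read as $0$ unless $E_0^n\in I$. The phase $\phi(n,t)$ is
the argument of $\alpha(\tau_n'(E)/t)e^{-itE}v_n(E+i\eta)$ at the root
$E\in I$ of $\tau_n(E)=t$ nearest to $E_0^n$, and is $0$ if this is
undefined. It does not depend on $g$.

Formula \eqref{asym} also holds for $J_0$, with a phase $\phi_0$. Set
$\Xi_\pm\equiv\phi-\phi_0$ when $\pm\sqrt{4-n^2/t^2}$ lies in one of our
intervals, and $\Xi_\pm\equiv0$ otherwise. Then
$U(t)\F_0^*g-e^{-itJ}\F^*g\to0$ for every $I$ and every $g\in C_c(I)$. These
$g$ span a dense subspace of $L^2(S)$, and $\|U(t)\|\le2$. The theorem
follows.
\end{proof}

We end with the example. It is built from the spectral side, by repeatedly
inserting a factor that is close to $1$ in measure but changes the
Szeg\H o integral by a fixed amount.

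\begin{proof}[Proof of Theorem \ref{T3}]
Consider the inner function
\[
\Sigma(w)=\exp\Big(-\frac{1+w}{1-w}\Big)=\sum_{l\ge0}d_lw^l.
\]
Its coefficients are real and $d_0d_1\ne0$. Choose real polynomials $P_\nu$
with $P_\nu(0)>0$, no zeros in the closed unit disc, $|P_\nu|\ge1$ on the
circle, and
\[
\|P_\nu^{-1}-\Sigma\|_{L^2(d\tht)}\le2^{-\nu},\qquad
\int_{-\pi}^\pi\Lambda(2\ln|P_\nu(e^{i\tht})|)\,d\tht\le2^{-\nu}.
\]
Long Taylor polynomials of $1/\Sigma(rw)$ with $r$ close to $1$ have these
properties. Indeed, $-\ln|\Sigma(re^{i\tht})|$ is the Poisson kernel, which
is positive, is bounded in $L^1$, and tends to $0$ a.e., while
$\Lambda(s)=o(s)$.

For integers $k_\nu$ to be chosen, let
$Q_\nu(w)=\prod_{j\le\nu}P_j(w^{k_j})$. Let $\mu_\nu$ be the probability
measure on $[-2,2]$ with density proportional to
$\sin\tht\,|Q_\nu(e^{i\tht})|^{-2}$ at $x=2\cos\tht$. Denote its Jacobi
matrix and transform by $J_\nu$ and $\F_\nu$. The functions $|Q_\nu|^{-2}$
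decrease to an a.e.\ positive limit, because
$\sum_\nu\|1-|P_\nu|^{-1}\|_{L^1}<\infty$. So $\mu_\nu$ converges in total
variation to an a.c.\ measure $\mu$ with $\mu'>0$ a.e.\ on $[-2,2]$. Its
matrix $J$ has $a_n\to1$ and $b_n\to0$ \cite{D1}. Subadditivity of $\Lambda$
gives $\int\Lambda(|\ln\mu'|)\,dx<\infty$.

For $v\in(0,2)$ let $\Psi(v)=-v\arcsin(v/2)-\sqrt{4-v^2}$. Then
$\Psi'=-\arcsin(v/2)$, and $\Psi''$ takes all values below $-\frac12$. The
function
\[
H(x)=\sum_{l\ge0}d_ld_{l+1}e^{i(2l+1)x}
\]
is continuous, periodic, and not identically zero. So $H(\Psi''(v_0)/2)\ne0$
for some $v_0\in(0,2)$. Let $0\ne g\in C_c^\infty(0,2)$ be supported very
close to $\sqrt{4-v_0^2}$, and let $V\subset(0,2)$ be a compact interval
with $v_0$ in its interior. We will test the evolution with
\[
T_k(x)\equiv\sum_{n/k^2\in V}|x_n|^2\,e^{-ik\Psi'(n/k^2)},
\]
which satisfies
$|T_k(x)-T_k(x')|\le(\|x\|+\|x'\|)\,\big\||x|-|x'|\big\|$.

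Fix $k_1,\dots,k_{\nu-1}$, write $k=k_\nu$ and $t=k^2$, and let
$k\to\infty$. For $n/t\in V$ we eventually have $n>\deg Q_\nu$. The
Bernstein--Szeg\H o formula \cite[Theorem 2.6]{Sz} then reads
\[
(\F_\nu\delta_n)(2\cos\tht)=(\pi\sin\tht)^{-1/2}
\im\big(e^{in\tht}\,\overline{Q_\nu}/|Q_\nu|\big).
\]
Hence
\[
(e^{-itJ_\nu}\F_\nu^*g)_n=\int_{-\pi}^\pi G(\tht)\,
\frac{\overline{P_\nu}}{|P_\nu|}(e^{ik\tht})\,e^{in\tht-2it\cos\tht}\,d\tht,
\]
where $G$ is smooth and independent of $k$, and $|G|$ does not depend on
$\nu$. By Parseval's identity, replacing $\overline{P_\nu}/|P_\nu|$ by
$\Sigma$ costs $O(2^{-\nu})$ in $\ell^2$. Replacing $\Sigma$ by a long
partial sum costs arbitrarily little. Both bounds are uniform in $k$.

By stationary phase, the term $w^l$ contributes
\[
t^{-1/2}A\Big(\frac{n+lk}t\Big)e^{it\Psi((n+lk)/t)}+O(t^{-3/2}).
\]
Here $A\not\equiv0$ is smooth and supported near $v_0$, and $|A|$ does not
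depend on $\nu$. With $v=n/t$, the phase is
$t\Psi(v)+lk\Psi'(v)+\frac12l^2\Psi''(v)+O(1/k)$. When we expand the square
in $T_k$, the Riemann--Lebesgue lemma removes all pairs $(l,l')$ except
those with $l=l'+1$. Therefore
\begin{equation}\label{test}
\limsup_{k\to\infty}\big|T_k(e^{-ik^2J_\nu}\F_\nu^*g)-h_0\big|\le C2^{-\nu},
\end{equation}
where $h_0\equiv\int|A(v)|^2H(\Psi''(v)/2)\,dv$. We have $h_0\ne0$ if
$\supp g$ is small enough. The same computation with $\Sigma$ replaced by
$1$, and a density argument, show that
\begin{equation}\label{test0}
T_k(e^{-ik^2J_0}f)\to0\qquad\text{for all }f\in\Ran\chi_{(0,2)}(J_0).
\end{equation}

We now choose the $k_\nu$. For a probability measure $\sigma$ on $[-2,2]$
with infinite support, and for $n\le2k_j^2$, let
\[
x^j_n(\sigma)\equiv\int e^{-ik_j^2E}\,\frac{g(E)}{\sqrt{\mu_j'(E)}}\,
p_{n-1}(E;\sigma)\,d\sigma(E).
\]
These numbers are weakly continuous in $\sigma$, and
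$\mu_\nu\to\mu_{\nu-1}$ weakly as $k_\nu\to\infty$. So we can choose
$k_\nu>k_{\nu-1}$ inductively so that the difference in \eqref{test} is at
most $2C2^{-\nu}$ at $k=k_\nu$, and
$\|x^j(\mu_\nu)-x^j(\mu_{\nu-1})\|\le2^{-\nu}$ for all $j<\nu$. Then
$T_{k_j}(x^j(\mu))\to h_0$.

Finally, $x^j(\mu)$ consists of the first $2k_j^2$ entries of
$e^{-ik_j^2J}\F^*(g\sqrt{\mu'/\mu_j'})$, and $g\sqrt{\mu'/\mu_j'}\to g$ in
$L^2$ by dominated convergence. So $\psi\equiv\F^*g$ satisfies
$T_{k_j}(e^{-ik_j^2J}\psi)\to h_0\ne0$. By \eqref{test0}, no $f$ can satisfy
\eqref{modulus}.
\end{proof}

\end{document}
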